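\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\Rev}{\textnormal{\textsc{Rev}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Learning Exactly Truthful Auctions by Rescaling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A seller offers $k$ goods to $n$ additive buyers, whose values are independent and regular, and known to her only through samples. Earlier learning procedures either lose a constant fraction of the revenue or produce an auction that is only approximately truthful. We show that neither concession is needed:
\[
\mathrm{poly}\bigl(n,k,\ln(1/\eps)\bigr)\cdot\eps^{-4}
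\]
samples suffice to find an exactly dominant-strategy auction that earns a $1-\eps$ fraction of the optimal dominant-strategy revenue. The values need not be bounded. The same holds, with an additive error, for bounded values whose distributions have polynomially many modes. The proof extends the mechanism rescaling of Hart and Nisan to random, nonlinear changes of units.
\end{abstract}

\section{Introduction}

A seller who faces one buyer, and is not quite sure of the distribution of his values, can protect herself by taking a small percentage off every price. The buyer picks his favorite entry from the cheaper menu, so he has no reason to lie, and little revenue is lost. Hart and Nisan \cite{HN25} give a sharp form of this argument, whose origins go back to \cite{BBHM08}. Their proof rests on the observation that the discounted mechanism is the original one \emph{rescaled}, that is, run in different units.

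Now let there be two buyers, Ann and Bob, and two goods, an apple and a pear. Suppose that Ann barely prefers the apple at the prices she faces, and that Bob gets the pear. A discount may tip Ann toward the pear, which is then sold twice. The seller can avoid this by rescaling the whole auction, which keeps it truthful and feasible. But the rescaling changes Ann's bid, and Bob's menu may depend on her bid in an arbitrary way. It is no longer clear that any revenue survives.

This difficulty arises whenever an auction is to be \emph{learned}. In the model of Cole and Roughgarden \cite{CR14} the values are independent and regular in the sense of Myerson \cite{Mye81}. The seller sees samples, and must produce a truthful auction that earns a $1-\eps$ fraction of the optimal revenue. They show that polynomially many samples suffice for one good, and ask for such bounds in other settings. The single-parameter case is by now well understood \cite{DHP16,GN17,HMR18,GHZ19}.

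For several buyers and several goods there are two kinds of results. One can learn simple auctions that are exactly truthful and earn a constant fraction of the optimum \cite{GK16,MR16,CD17}. Or, for bounded values, one can come within $\eps$ of the optimum with an auction that is approximately truthful, as shown by Gonczarowski and Weinberg \cite{GW21}; see also \cite{BCD20}. Gonczarowski and Weinberg leave open whether their dominant-strategy result can be made exact.\footnote{See the discussion around their Open Problems 2 and 3. Some restriction on the correlation between the goods is necessary, even for one buyer \cite{DHN14}.}

We obtain exact truthfulness and near-optimality together. From now on an \emph{auction} is always individually rational and dominant-strategy incentive compatible at every profile of nonnegative bids. It may use lotteries. We write $R(\mu;X)$ for the expected revenue of the auction $\mu$ when the $nk$ values are given by the random vector $X$, and $\Rev(X)$ for the supremum over all auctions. A \emph{sample} is an independent copy of $X$. In the following three theorems $c$ is an absolute constant.

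\begin{theorema}\label{th:A}
For all $n,k$ and $0<\eps,\delta<1/2$ there is a procedure that maps at most
\[
\bigl(nk+\ln(1/\eps)\bigr)^{c}\,\eps^{-4}\ln(1/\delta)
\]
samples to an auction $\mu$, with the following guarantee. If the coordinates of $X$ are independent and regular, then with probability at least $1-\delta$,
\[
R(\mu;X)\geq(1-\eps)\,\Rev(X).
\]
\end{theorema}

The distributions may differ across buyers and goods, and may have infinite expectations. The probability $\delta$ concerns only the revenue, since the output is truthful for every sample. The exponent $4$ cannot be lowered below $3$, even for one buyer and one good \cite{HMR18}. Under a mild bound on the densities we attain $3$; see Section \ref{s:tails}.

For bounded values, regularity can be replaced by a bound on the number of modes. Call a distribution \emph{unimodal} if, apart from a possible atom at one point, it has a density that is nondecreasing to the left of that point and nonincreasing to its right.

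\begin{theorema}\label{th:B}
For all $n,k,m$ and $0<\eps,\delta<1/2$ there is a procedure that maps at most $(nk+m+\ln(1/\eps))^{c}\eps^{-4}\ln(1/\delta)$ samples to an auction $\mu$, with the following guarantee. If the coordinates of $X$ are independent, and each is a mixture of at most $m$ unimodal distributions on $[0,1]$, then $R(\mu;X)\geq\Rev(X)-\eps$ with probability at least $1-\delta$.
\end{theorema}

When bounded distributions can be learned in total variation, for instance when their supports are small, it suffices to optimize for the estimate; see \cite{GHTZ21}. That route is not available here. Already the increasing densities on $[0,1]$, which are both regular and unimodal, cannot be learned in total variation from any fixed number of samples \cite{Bir87}, because they can spread their mass over arbitrarily many scales near $1$. What samples do reveal is the distribution function. The following analogue of the Hart--Nisan theorem shows that this is enough.

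\begin{theorema}\label{th:C}
Let $Y$ satisfy the assumptions of Theorem \ref{th:B}, let $\mu$ be an auction, and let $0<\gamma<1/e$. There is an auction $\mu^{\ast}$ such that
\[
R(\mu^{\ast};X)\geq R(\mu;Y)-(nk+m)^{c}\sqrt[3]{\gamma\ln(1/\gamma)}
\]
for every $X$ with independent coordinates in $[0,1]$ whose marginal distribution functions are uniformly within $\gamma$ of those of $Y$.
\end{theorema}

The idea is to give each of the $nk$ values its own change of units, which may moreover vary along the axis. Exact truthfulness survives such a rescaling if a small fraction of the supply is sold at random posted prices. We choose rescalings that fix the modes, and therefore barely change $Y$. Averaging over them produces an auction that is smooth on a logarithmic scale around each mode. This smoothness lets us erase, again with exact truthfulness, the dependence on the innermost scales. The revenue of the resulting auction is then a simple enough function of the values to be estimated from samples.

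Besides the rescaling of \cite{HN25}, we borrow several devices. Mixing in a strictly truthful mechanism to absorb small incentive errors appears in \cite{NST12,FKKV13}. Random perturbations of the bids are used for robustness, with approximate truthfulness, in \cite{BCD20}. The logarithmic scale is the usual one for monotone densities \cite{Bir87}, and the separate treatment of a single very high value follows \cite{BGN17}.

Like those of \cite{GW21}, our results bound the number of samples and not the running time. They do not cover arbitrary marginals, and the benchmark is the best dominant-strategy auction rather than the best Bayesian one. They do extend to unit-demand buyers and to all downward-closed constraints; see Section \ref{s:other}.

\section{The Model\label{s:model}}

Put $N:=nk$. A profile of values is a vector $x\in\R_{+}^{N}$, with one coordinate for each pair of a buyer and a good. The coordinates of buyer $i$ form the set $K_{i}$. We write $\Vert x\Vert$ for the $\ell_{1}$-norm, $e^{j}$ for the $j$th unit vector, and $x\wedge\tau$ for the vector with coordinates $\min\{x_{j},\tau\}$.

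An allocation is a vector $q\in[0,1]^{N}$ of probabilities. It is feasible if the probabilities of each good sum to at most $1$. All that we use about the set $\Gamma$ of feasible allocations is that
\begin{equation}\label{eq:Gamma}
\begin{gathered}
\Gamma\subseteq[0,1]^{N}\text{ is compact, convex and downward closed,}\\
\text{and contains }e^{1},\dots,e^{N}.
\end{gathered}
\end{equation}

A \emph{rule} on a product set $D\subseteq\R_{+}^{N}$ consists of Borel functions $q:D\rightarrow\R^{N}$ and $b_{1},\dots,b_{n}:D\rightarrow\R$, the allocation and the buyers' payoffs. Buyer $i$ pays $s_{i}(x):=\sum_{j\in K_{i}}x_{j}q_{j}(x)-b_{i}(x)$, and the total payment is $S:=\sum_{i}s_{i}$. The rule is \emph{individually rational} (IR) if all $b_{i}\geq0$. It is \emph{incentive compatible} (IC) if
\begin{equation}\label{eq:IC}
b_{i}(y)\geq b_{i}(x)+q(x)\cdot(y-x)
\end{equation}
whenever $x,y\in D$ differ only in coordinates of $K_{i}$. An \emph{auction} is an IC and IR rule on $\R_{+}^{N}$ with $q(x)\in\Gamma$ and $s_{i}(x)\geq0$ for all $x$ and $i$. Thus $0\leq S(x)\leq\Vert x\Vert$, and $R(\mu;X):=\E[S(X)]$.

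A nonnegative random variable $Z$ is \emph{regular} if $G(v):=1/\Prob[Z\geq v]$ is convex on the part of $\R_{+}$ where it is finite.\footnote{When $Z$ has a density, its virtual value is $v-G(v)/G^{\prime}(v)$, and convexity of $G$ is Myerson's condition that this be nondecreasing; see \cite{Ewe13}. The definition also allows an atom at the top of the support.}

We need two elementary facts. The first lets us ignore inconvenient profiles.

\begin{lemma}\label{l:extend}
Consider a continuous IC and IR rule on a compact product set $D$, with allocations in $\Gamma$. There is an auction whose total payment at every $x\in D$ is at least that of the rule.
\end{lemma}

\begin{proof}
Call a bid \emph{admissible} if it lies in the bidder's factor of $D$. If some other buyer's bid is inadmissible, buyer $i$ gets and pays nothing. Otherwise his menu consists of the outcomes that the rule gives to his admissible bids, together with getting and paying nothing. With an admissible bid he keeps his outcome. With any other bid he gets a best entry, which can be selected measurably by compactness and continuity.

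This is IC and IR. It is feasible because outside $D$ at most one buyer is served. Finally, subtract from each buyer's payment the amount, at most $0$, that he would pay if he bid $0$. This preserves IC, and now the bid $0$ costs nothing. Hence IC implies both IR and $s_{i}\geq0$.
\end{proof}

The second says that, as a function of one value, the revenue is a mixture of posted prices plus a bounded term.

\begin{lemma}\label{l:line}
Fix an auction, a coordinate $j$, and the other coordinates $x_{-j}$. The function $a(v):=q_{j}(v,x_{-j})$ is nondecreasing, and with $p_{u}:=\inf\{v:a(v)>u\}$ we have
\[
S(v,x_{-j})=\int_{0}^{1}p_{u}\,\one_{a(v)>u}\,\mathrm{d}u+B(v),\qquad\text{where }|B(v)|\leq\Vert x_{-j}\Vert.
\]
\end{lemma}

\begin{proof}
Let $j\in K_{i}$. By IC, $a$ is nondecreasing and $b_{i}(v,x_{-j})=b_{i}(0,x_{-j})+\int_{0}^{v}a$. The integral in the statement equals $va(v)-\int_{0}^{v}a$. Therefore
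\[
B(v)=\Bigl(\sum_{i^{\prime}\neq i}s_{i^{\prime}}+\sum_{l\in K_{i}\setminus\{j\}}x_{l}q_{l}\Bigr)(v,x_{-j})-b_{i}(0,x_{-j}),
\]
which is a difference of two numbers in $[0,\Vert x_{-j}\Vert]$.
\end{proof}

\section{Rescaling Value by Value\label{s:rescale}}

Until Section \ref{s:tails} the values lie in an interval $[0,\tau]$, with $\tau\geq1$. Hart and Nisan run a mechanism on $\lambda x$ in place of $x$. The next lemma replaces $\lambda x$ with $\phi(x):=(\phi_{1}(x_{1}),\dots,\phi_{N}(x_{N}))$.

\begin{lemma}\label{l:rescale}
Let $(q,b)$ be an auction, and let $0<\eta\leq1$. For each $j$ let $\phi_{j}(v)=\int_{0}^{v}\phi_{j}^{\prime}$, where $|\phi_{j}^{\prime}-1|\leq\eta$ and $\phi_{j}^{\prime}$ has total variation at most $\eta$ on $[0,\tau]$. Let $\psi_{j}(v)$ be the variation of $\phi_{j}^{\prime}$ on $[0,v]$. Then
\[
q_{j}^{\phi}(x):=\phi_{j}^{\prime}(x_{j})\,q_{j}(\phi(x))+\psi_{j}(x_{j}),\qquad
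b_{i}^{\phi}(x):=b_{i}(\phi(x))+\sum_{j\in K_{i}}\int_{0}^{x_{j}}\psi_{j}
\]
is an IC and IR rule on $[0,\tau]^{N}$. It satisfies $q^{\phi}\geq0$ and
\[
|q_{j}^{\phi}(x)-q_{j}(\phi(x))|\leq2\eta,\qquad|S^{\phi}(x)-S(\phi(x))|\leq4\eta\Vert x\Vert.
\]
\end{lemma}

\begin{proof}
For every constant $a\in[0,1]$ the function $a\phi_{j}^{\prime}+\psi_{j}$ is nondecreasing. Taking $a=q_{j}(\phi(x))$ and integrating from $x_{j}$ to $y_{j}$ gives
\[
q_{j}(\phi(x))\bigl(\phi_{j}(y_{j})-\phi_{j}(x_{j})\bigr)+\int_{x_{j}}^{y_{j}}\psi_{j}\;\geq\;q_{j}^{\phi}(x)(y_{j}-x_{j}).
\]
Sum over $j\in K_{i}$ and add the IC inequality between $\phi(x)$ and $\phi(y)$. The result is (\ref{eq:IC}) for the new rule. IR and the bounds on $q^{\phi}$ are immediate. Finally,
\[
S^{\phi}(x)-S(\phi(x))=x\cdot\bigl(q^{\phi}(x)-q(\phi(x))\bigr)+(x-\phi(x))\cdot q(\phi(x))-\sum_{j}\int_{0}^{x_{j}}\psi_{j},
\]
and the three terms are bounded in absolute value by $2\eta\Vert x\Vert$, $\eta\Vert x\Vert$ and $\eta\Vert x\Vert$.
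\end{proof}

We now choose the rescalings. Fix finitely many points of $[0,\tau]$, including $0$ and $\tau$, and call them \emph{centers}. An open interval $I=(\alpha,\beta)$ between consecutive centers is a \emph{cell}. On $I$ we use the coordinate
\[
\xi(v):=\ln\frac{v-\alpha}{\beta-v}.
\]
For real $t$, let $\phi_{t}$ be the map that fixes every center and adds $t$ to $\xi$ in every cell. Near $\alpha$ it multiplies the distance to $\alpha$ by about $e^{t}$, and near $\beta$ it multiplies the distance to $\beta$ by about $e^{-t}$. Its derivative on $I$ is
\[
\phi_{t}^{\prime}(v)=\frac{e^{t}}{(1-z+e^{t}z)^{2}},\qquad z:=\frac{v-\alpha}{\beta-\alpha},
\]
which runs monotonically from $e^{t}$ to $e^{-t}$. Put $\phi_{t}^{\prime}:=1$ at the centers. If there are at most $M$ cells and $|t|\leq\kappa\leq1/(8M)$, then $\phi_{t}$ meets the conditions of Lemma \ref{l:rescale} with $\eta=8M\kappa$.

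A distribution $P$ on $[0,\tau]$ is \emph{$M$-tame} if centers can be chosen so that there are at most $M$ cells, and every cell $I=(\alpha,\beta)$ satisfies $\beta\leq2\alpha+1$ and
\begin{equation}\label{eq:tame}
\Vert\phi_{t}P_{I}-P_{I}\Vert\leq6|t|\,P(I)\qquad\text{for all }t.
\end{equation}
Here $P_{I}$ is the restriction of $P$ to $I$, the measure $\phi_{t}P_{I}$ is its image, and the norm of a signed measure is its total absolute mass. Tameness implies $\tau<2^{M}$.

\begin{lemma}\label{l:tame}
(i) A mixture of $m$ unimodal distributions on $[0,1]$ is $(m+1)$-tame.

(ii) If $Z$ is regular, $u\leq\tau$, and $\Prob[Z\geq u]\geq2^{-m}$, then the distribution of $Z\wedge u$ is $(m+\log_{2}\tau+3)$-tame.
\end{lemma}

\begin{proof}
Suppose that $P_{I}$ has a density $f$. Then $\phi_{-t}P_{I}$ has the density $f(\phi_{t}(v))\phi_{t}^{\prime}(v)$. If this is at most $e^{3|t|}f(v)$, then the two measures, having equal mass, are at distance at most $2(1-e^{-3|t|})P(I)\leq6|t|P(I)$. The distance in (\ref{eq:tame}) is the same for $t$ and $-t$. So it suffices to show, for $t$ of one sign, that
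\begin{equation}\label{eq:dom}
f(\phi_{t}(v))\leq e^{2|t|}f(v).
\end{equation}

(i) Take as centers $0$, $1$ and the $m$ modes. On each cell the density of each component is monotone, so it satisfies (\ref{eq:dom}) for one sign of $t$. Inequality (\ref{eq:tame}) passes to mixtures.

(ii) The function $G$ is continuous, convex and nondecreasing on $[0,u]$. Take as centers $0$, $u$, $\tau$, the powers of $2$ in $[1,\tau]$, and the points of $[0,u]$ at which $G$ equals $2,4,\dots,2^{m}$. Cells above $u$ have no mass. On any other cell $G(\beta)\leq2G(\alpha)$ and $f=G^{\prime}/G^{2}$. Let $t<0$ and $w:=\phi_{t}(v)<v$. Since $\beta-w\leq e^{|t|}(\beta-v)$, convexity gives
\[
G(v)-G(w)\leq\frac{v-w}{\beta-v}\bigl(G(\beta)-G(v)\bigr)\leq(e^{|t|}-1)\,G(w).
\]
Together with $G^{\prime}(w)\leq G^{\prime}(v)$ this yields (\ref{eq:dom}).
\end{proof}

\section{Revenue Robustness\label{s:robust}}

Call a random vector $X$ \emph{normalized} if its coordinates are independent, lie in $[0,\tau]$, and satisfy $v\,\Prob[X_{j}\geq v]\leq1$ for all $v$. The last condition is automatic when $\tau=1$, and it implies $\E[X_{j}]\leq1+\ln\tau$.

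For $0<\kappa<1/e$ put $V:=\kappa^{-2}\ln(1/\kappa)$. The \emph{test functions} on $[0,\tau]$ are the functions into $[0,1]$ of total variation at most $V$, and the functions $v\,\one_{[v,\tau]}$ for $v\in[0,\tau]$. Define
\[
\mathrm{D}_{\kappa}(X,Y):=\max_{j}\;\sup_{h}\;\bigl|\E[h(X_{j})]-\E[h(Y_{j})]\bigr|,
\]
where $h$ ranges over the test functions. This satisfies the triangle inequality. All three theorems rest on the following statement.

\begin{proposition}\label{p:robust}
There is an absolute constant $c$ for which the following holds. Let $M\geq\max\{N,2\}$, let $Y$ be normalized with $M$-tame marginals, let $\mu$ be an auction, and let $0<\kappa<1/e$. Then there is an auction $\mu^{\ast}$ such that
\[
R(\mu^{\ast};X)\geq R(\mu;Y)-M^{c}\kappa
\]
for every normalized $X$ with $\mathrm{D}_{\kappa}(X,Y)\leq\kappa$.
\end{proposition}

In the proof, $c$ denotes absolute constants that may change from line to line, and $A\lesssim B$ means $A\leq M^{c}B$. For example, $\E\Vert X\Vert\lesssim1$ for every normalized $X$, because $\tau<2^{M}$. In particular $R(\mu;Y)\lesssim1$. We may therefore assume that $\kappa$ is smaller than a large fixed power of $1/M$, since otherwise the auction that sells nothing will do.

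Each coordinate $j$ has the centers given by the tameness of $Y_{j}$. We write $d_{j}(v)$ for the distance from $v$ to the nearest of them, and $d_{j}$ for $d_{j}(x_{j})$.

\subsection{Averaging}

Let $t=(t_{1},\dots,t_{N})$ be random, with $t_{j}/\kappa$ drawn independently from a fixed smooth density supported in $[-1,1]$. Let $\phi_{t}(x)$ apply $\phi_{t_{j}}$ to the $j$th coordinate. Apply Lemma \ref{l:rescale} to $\mu=(q,b)$ and $\phi_{t}$, and average over $t$. This gives an IC and IR rule $(\bar{q},\bar{b})$ with $\bar{q}\geq0$ and
\begin{equation}\label{eq:bar}
|\bar{q}_{j}(x)-\E_{t}q_{j}(\phi_{t}(x))|\lesssim\kappa,\qquad|\bar{S}(x)-\E_{t}S(\phi_{t}(x))|\lesssim\kappa\Vert x\Vert.
\end{equation}

Inside a cell, averaging over $t_{l}$ is a convolution in the coordinate $\xi$. It turns a function bounded by $1$ into a smooth function whose first and second derivatives in $\xi$ are $O(1/\kappa)$ and $O(1/\kappa^{2})$. Moreover, $|\xi^{\prime}|\leq2/d_{l}$ and $|\xi^{\prime\prime}|\leq1/d_{l}^{2}$. Hence, if $l,l^{\prime}\neq j$ and $x_{l},x_{l^{\prime}}$ are not centers,
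\begin{equation}\label{eq:smooth}
|\partial_{l}\bar{q}_{j}(x)|\lesssim\frac{1}{\kappa d_{l}},\qquad|\partial_{l}\partial_{l^{\prime}}\bar{q}_{j}(x)|\lesssim\frac{1}{\kappa^{2}d_{l}d_{l^{\prime}}}.
\end{equation}
The same change of variables shows that $\bar{q}$ and $\bar{b}$ are jointly continuous in any set of coordinates that range over cells, the others being fixed.

The rescaling costs little under $Y$. Replace $Y_{j}$ with $\phi_{t_{j}}(Y_{j})$ one coordinate at a time. When $x_{j}$ lies in the cell $(\alpha,\beta)$ we have $0\leq S(x)\leq2\alpha+1+\Vert x_{-j}\Vert$, and the coordinates already replaced have at most doubled. By (\ref{eq:tame}) and independence, one replacement changes the revenue by at most $6\kappa(1+2\E\Vert Y\Vert)$. Thus
\begin{equation}\label{eq:cost}
\E_{t}R(\mu;\phi_{t}(Y))\geq R(\mu;Y)-M^{c}\kappa.
\end{equation}

\subsection{Erasing the Innermost Scales}

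The averaged rule may still oscillate on infinitely many scales near a center. We cut these off at a scale where $Y$ has little mass.

Consider the pairs $g=\kappa^{6a}$, $r=\kappa^{6}g$ for $a=1,\dots,NM+\lceil1/\kappa\rceil$. For each pair call $\{v:r<d_{j}(v)<g\}$ the \emph{moat} of coordinate $j$, and let $\nu(x)$ count the coordinates of $x$ that lie in their moats. Discard a pair if some cell has its length in $(r,g]$. At most $NM$ pairs are discarded. The moats of different pairs are disjoint, so one of the remaining pairs satisfies
\begin{equation}\label{eq:moat}
\E\bigl[(1+\Vert Y\Vert)\,\nu(Y)\bigr]\lesssim\kappa,\qquad\ln(\tau/r)\lesssim\kappa^{-1}\ln(1/\kappa).
\end{equation}
Fix it. Every cell now has length at most $r$ or more than $g$. Hence each moat consists of at most $2M$ open intervals, with lengths between $g/2$ and $2g$.

The connected components of $\{v:d_{j}(v)\leq r\}$ are the \emph{clusters}. Each has length at most $2Mr$. Choose a representative in every cluster, and let $\hat{x}$ be obtained from $x$ by moving each coordinate that lies in a cluster to its representative. The map $x_{j}\mapsto\hat{x}_{j}$ is nondecreasing. Put
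\[
\sigma(x):=\E_{t}S(\phi_{t}(\hat{x})).
\]
If the representatives are drawn independently from the conditional distributions of the $Y_{j}$ on the clusters,\footnote{In a cluster of probability $0$ take any point.} then $\hat{Y}$ is distributed like $Y$. By (\ref{eq:cost}) we can therefore fix them so that
\begin{equation}\label{eq:sigmaY}
\E[\sigma(Y)]\geq R(\mu;Y)-M^{c}\kappa.
\end{equation}

Let $D:=\{x\in[0,\tau]^{N}:\nu(x)=0\}$. This is a compact product set whose connected components are boxes. Each coordinate of $x\in D$ is either \emph{clustered} ($d_{j}\leq r$) or \emph{free} ($d_{j}\geq g$).

Running the averaged rule on $\hat{x}$ would not be truthful, because a buyer's clustered values differ from their representatives. We add two corrections. The first credits him with the difference:
\[
\Delta_{i}(x):=\sum_{j\in K_{i}\text{ clustered}}(x_{j}-\hat{x}_{j})\,\bar{q}_{j}(\hat{x}).
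\]
For $l\in K_{i}$ put $w_{l}(x):=\partial_{l}\Delta_{i}(x)$ if $l$ is free, and $w_{l}(x):=0$ otherwise. By (\ref{eq:smooth}),
\begin{equation}\label{eq:w}
|\Delta_{i}|\lesssim r,\qquad|w_{l}|\lesssim\frac{r}{\kappa d_{l}}\leq\kappa^{5}\quad\text{for free }l.
\end{equation}
The second correction is a small random posted price. Define $\chi_{j}$ on $[0,\tau]$ by $\chi_{j}(0)=\chi_{j}^{\prime}(0)=\kappa$ and
\[
\chi_{j}^{\prime\prime}(v):=
\begin{cases}
\kappa/r & \text{if }d_{j}(v)\leq r,\\
\kappa/g & \text{if }r<d_{j}(v)<g,\\
\kappa g/d_{j}(v)^{2} & \text{if }d_{j}(v)\geq g.
\end{cases}
\]
The integral of $\chi_{j}^{\prime\prime}$ over a cell is at most $6\kappa$, and so $\kappa\leq\chi_{j}^{\prime}\leq7M\kappa$. Now define a rule on $D$ by
\begin{align*}
q_{j}^{\circ}(x) & :=\bar{q}_{j}(\hat{x})+w_{j}(x)+\chi_{j}^{\prime}(x_{j}),\\
b_{i}^{\circ}(x) & :=\bar{b}_{i}(\hat{x})+\Delta_{i}(x)+\sum_{j\in K_{i}}\chi_{j}(x_{j}).
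\end{align*}

\begin{lemma}\label{l:exact}
The rule $(q^{\circ},b^{\circ})$ is continuous, IC and IR on $D$, and $q^{\circ}\geq0$.
\end{lemma}

\begin{proof}
Continuity holds on each box, since there the clustered coordinates of $\hat{x}$ are constant. IR and $q^{\circ}\geq0$ follow from (\ref{eq:w}) and $\chi_{j},\chi_{j}^{\prime}\geq\kappa$. For IC, let $x,y\in D$ differ only in $K_{i}$. All the sums below are over $K_{i}$.

\emph{Case 1: $x$ and $y$ lie in the same box.} By IC of the averaged rule,
\[
\bar{b}_{i}(\hat{y})\geq\bar{b}_{i}(\hat{x})+\sum_{l\text{ free}}\bar{q}_{l}(\hat{x})(y_{l}-x_{l}).
\]
The rest of buyer $i$'s allocation $q^{\circ}$ is the gradient of $\Delta_{i}+\sum\chi_{j}$ in his coordinates. It thus suffices to show that this function is convex in these coordinates on the box. For a direction $z$ put
\[
A:=\Bigl(\sum_{j\text{ clustered}}z_{j}^{2}\Bigr)^{1/2},\qquad F:=\Bigl(\sum_{l\text{ free}}z_{l}^{2}/d_{l}^{2}\Bigr)^{1/2}.
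\]
By (\ref{eq:smooth}), the second derivative of $\Delta_{i}$ along $z$ is at least
\[
-M^{c}\bigl(AF/\kappa+rF^{2}/\kappa^{2}\bigr)=-M^{c}\bigl(\kappa^{-1}AF+\kappa^{4}gF^{2}\bigr).
\]
That of $\sum\chi_{j}$ is
\[
\frac{\kappa}{r}A^{2}+\kappa gF^{2}\geq\kappa\sqrt{g/r}\,AF+\tfrac{1}{2}\kappa gF^{2}=\kappa^{-2}AF+\tfrac{1}{2}\kappa gF^{2}.
\]
Since $\kappa$ is small, the sum of the two is nonnegative.

\emph{Case 2: $x$ and $y$ lie in different boxes.} Put
\[
\Lambda_{j}:=\chi_{j}(y_{j})-\chi_{j}(x_{j})-\chi_{j}^{\prime}(x_{j})(y_{j}-x_{j})\geq0.
\]
This is the integral of $|y_{j}-v|\,\chi_{j}^{\prime\prime}(v)$ over the interval between $x_{j}$ and $y_{j}$. Use IC of the averaged rule between $\hat{x}$ and $\hat{y}$, together with $\Vert x-\hat{x}\Vert,\Vert y-\hat{y}\Vert,|\Delta_{i}|\lesssim r$. We get
\begin{equation}\label{eq:slack}
b_{i}^{\circ}(y)-b_{i}^{\circ}(x)-q^{\circ}(x)\cdot(y-x)\geq\sum_{j}\Lambda_{j}-\sum_{l}|w_{l}(x)|\,|y_{l}-x_{l}|-M^{c}r.
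\end{equation}
Let $l$ be free at $x$. If $|y_{l}-x_{l}|<d_{l}$, then $|w_{l}|\,|y_{l}-x_{l}|\lesssim\kappa^{5}g$ by (\ref{eq:w}). Suppose instead that $|y_{l}-x_{l}|\geq d_{l}$. Within distance $d_{l}/2$ of $x_{l}$ we have $\chi_{l}^{\prime\prime}\geq\kappa g/(3d_{l}/2)^{2}$, and so
\[
\Lambda_{l}\geq\frac{\kappa g}{9d_{l}}|y_{l}-x_{l}|\geq2|w_{l}|\,|y_{l}-x_{l}|.
\]
The right side of (\ref{eq:slack}) is therefore at least $\frac{1}{2}\sum_{j}\Lambda_{j}-M^{c}\kappa^{5}g$. Since the boxes differ, for some $j$ a whole interval of the moat lies between $x_{j}$ and $y_{j}$. Then $\Lambda_{j}\geq\frac{1}{2}(\kappa/g)(g/2)^{2}=\kappa g/8$, which makes the right side positive.
\end{proof}

It remains to restore feasibility. The vector $\tilde{q}(x):=\E_{t}q(\phi_{t}(\hat{x}))$ belongs to $\Gamma$, and $0\leq q^{\circ}\leq\tilde{q}+\eta\sum_{j}e^{j}$ for a constant $\eta\lesssim\kappa$. By (\ref{eq:Gamma}), $q^{\circ}/(1+N\eta)\in\Gamma$. Divide the whole rule by $1+N\eta$, and let $\mu^{\ast}$ be the auction that Lemma \ref{l:extend} provides. On $D$ we have
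\[
S^{\circ}(x)-\bar{S}(\hat{x})=\sum_{j}\Bigl(x_{j}w_{j}(x)+x_{j}\chi_{j}^{\prime}(x_{j})-\chi_{j}(x_{j})\Bigr),
\]
which is at most $M^{c}\kappa(1+\Vert x\Vert)$ in absolute value. Outside $D$ we have $\nu\geq1$, the payments of $\mu^{\ast}$ are nonnegative, and $\sigma(x)\lesssim1+\Vert x\Vert$. Together with (\ref{eq:bar}), this shows that the total payment of $\mu^{\ast}$ satisfies
\begin{equation}\label{eq:pointwise}
S^{\ast}(x)\geq\sigma(x)-M^{c}(1+\Vert x\Vert)(\kappa+\nu(x))\qquad\text{for all }x\in[0,\tau]^{N}.
\end{equation}

\subsection{Changing the Distribution}

\begin{proof}[Proof of Proposition \ref{p:robust}]
Let $X$ be normalized with $\mathrm{D}_{\kappa}(X,Y)\leq\kappa$. By (\ref{eq:sigmaY}) and (\ref{eq:pointwise}) it suffices to show that
\begin{equation}\label{eq:two}
\E\bigl[(1+\Vert X\Vert)\,\nu(X)\bigr]\lesssim\kappa\qquad\text{and}\qquad\bigl|\E[\sigma(X)]-\E[\sigma(Y)]\bigr|\lesssim\kappa.
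\end{equation}
The two kinds of test functions show that for $J=[v,\tau]$, and in the limit also for $J=(v,\tau]$,
\begin{equation}\label{eq:ray}
(1+v)\,\bigl|\Prob[X_{j}\in J]-\Prob[Y_{j}\in J]\bigr|\leq2\kappa.
\end{equation}

Let $J$ be an interval of the $j$th moat, with left endpoint $v$. Its length is at most $1$, so independence and (\ref{eq:ray}) give
\[
\E\bigl[(1+\Vert X\Vert)\one_{X_{j}\in J}\bigr]\lesssim(1+v)\Prob[X_{j}\in J]\leq\E\bigl[(1+Y_{j})\one_{Y_{j}\in J}\bigr]+4\kappa.
\]
Summing over $j$ and $J$ and using (\ref{eq:moat}) proves the first bound in (\ref{eq:two}).

For the second, replace $Y_{j}$ with $X_{j}$ one coordinate at a time. Condition on the other coordinates and on $t_{-j}$, and let $z$ be the resulting vector $(\phi_{t}(\hat{x}))_{-j}$. We have $\E\Vert z\Vert\lesssim1$. Split $S(\cdot,z)$ as in Lemma \ref{l:line}.

For fixed $u$ and $t_{j}$, the set of $x_{j}$ with $a(\phi_{t_{j}}(\hat{x}_{j}))>u$ is empty or of the form $[v,\tau]$ or $(v,\tau]$. In the latter cases $p_{u}\leq2(1+v)$. By (\ref{eq:ray}), the posted prices contribute at most $4\kappa$ to the difference.

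The remaining part is the function $x_{j}\mapsto\E_{t_{j}}B(\phi_{t_{j}}(\hat{x}_{j}))$. It is bounded by $\Vert z\Vert$ and is constant on each cluster. Outside the clusters its derivative in $\xi$ is $O(\Vert z\Vert/\kappa)$, and in each cell $\xi$ ranges there over an interval of length at most $2\ln(\tau/r)$. By (\ref{eq:moat}) its total variation is $\lesssim V\Vert z\Vert$. Up to an additive constant it is therefore $M^{c}\Vert z\Vert$ times a test function, and it contributes at most $M^{c}\kappa\Vert z\Vert$. Taking expectations and summing over $j$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:C}]
Take $\tau=1$, $M=N+m$, and $\kappa=(\gamma\ln(1/\gamma))^{1/3}\geq\gamma$. If $\kappa\geq1/e$ there is nothing to prove. Otherwise every test function has variation at most $V$, so $\mathrm{D}_{\kappa}(X,Y)\leq V\gamma\leq\kappa$. Apply Lemma \ref{l:tame}(i) and Proposition \ref{p:robust}.
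\end{proof}

\section{Learning from Samples\label{s:learn}}

Given $T$ samples of $X$, let $\tilde{X}$ have the empirical marginals. The seller proceeds as follows. She picks any normalized $Y$ with $M$-tame marginals and $\mathrm{D}_{\kappa}(Y,\tilde{X})\leq\kappa/2$. She then picks an auction $\mu$ with $R(\mu;Y)\geq\Rev(Y)-\kappa$, and announces the auction $\mu^{\ast}$ of Proposition \ref{p:robust}. If there is no such $Y$, she sells nothing.

\begin{proposition}\label{p:learn}
There are absolute constants $c,C$ for which the following holds. Let $M\geq\max\{N,2\}$ and $0<\delta<1/2$. Let $X$ and $X^{\prime}$ be normalized, where $X^{\prime}$ has $M$-tame marginals and $\mathrm{D}_{\kappa}(X,X^{\prime})\leq\kappa/4$. If
\[
T\geq C\,(\kappa^{-4}+\tau\kappa^{-2})\ln^{2}(N\tau/\kappa)\ln(1/\delta),
\]
then with probability at least $1-\delta$ the announced auction earns at least $\Rev(X^{\prime})-M^{c}\kappa$ from $X$.
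\end{proposition}

\begin{proof}
We use the relative deviation bound of Vapnik and Chervonenkis \cite[Theorem 5.1]{BBL05}. It implies that, for a class of sets of VC dimension $\omega$, with probability at least $1-\delta$ every set $A$ in the class has empirical frequency within
\[
O\Bigl(\sqrt{P(A)\,\ell/T}+\ell/T\Bigr)
\]
of its probability $P(A)$, where $\ell:=\omega\ln T+\ln(1/\delta)$. Apply this in each coordinate to two classes, with $\delta/(2N)$ in place of $\delta$.

The first class consists of the sets $[v,\tau]$. Here $\omega=1$ and $P([v,\tau])\leq1/v$, so the test function $v\one_{[v,\tau]}$ has error $O(\sqrt{\tau\ell/T}+\tau\ell/T)$.

The second consists of the unions of at most $\lceil V\rceil$ intervals, for which $\omega=2\lceil V\rceil$. If $h$ maps into $[0,1]$ and has variation at most $V$, then $\{h>u\}$ is a union of $n_{u}$ intervals, where $\int_{0}^{1}n_{u}\,\mathrm{d}u\leq V/2+1\leq V$. This set splits into at most $n_{u}/V+1$ members of the class. Integrating over $u$, the error of $h$ is at most twice the largest error in the class.

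For the stated $T$ we get $\mathrm{D}_{\kappa}(X,\tilde{X})\leq\kappa/4$ with probability at least $1-\delta$. In this event $X^{\prime}$ is an eligible choice of $Y$. Any eligible $Y$ is within $\kappa$ of both $X$ and $X^{\prime}$. Proposition \ref{p:robust} gives $R(\mu^{\ast};X)\geq\Rev(Y)-M^{c}\kappa$. Applied with $X^{\prime}$ as the tame vector, it also gives $\Rev(Y)\geq\Rev(X^{\prime})-M^{c}\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:B}]
Use Lemma \ref{l:tame}(i) and Proposition \ref{p:learn} with $\tau=1$, $X^{\prime}=X$, $M=N+m$ and $\kappa=\eps/M^{c}$.
\end{proof}

\section{Unbounded Values\label{s:tails}}

A regular distribution may have so heavy a tail that a nearly optimal auction draws much of its revenue from values that no sample will show. We prove that this revenue can be collected at moderate prices instead. Regularity enters through one inequality. Since $G$ is convex and $G(0)=1$, the ratio $(G(v)-1)/v$ is nondecreasing, and hence
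\begin{equation}\label{eq:regular}
v\,\Prob[Z\geq v]\geq\bigl(1-\Prob[Z\geq v]\bigr)\;p\,\Prob[Z\geq p]\qquad\text{for }0<v\leq p.
\end{equation}

\begin{proposition}\label{p:tail}
Let the coordinates of $X$ be independent and regular, with $v\,\Prob[X_{j}\geq v]\leq1$ for all $v$ and $j$. Let $\tau\geq4$, and put $\theta:=N^{2}\ln\tau/\tau$. Then

(i) $R(\mu;X)\geq R(\mu;X\wedge\tau)-O(\theta)$ for every auction $\mu$, and

(ii) $\Rev(X\wedge\tau)\geq\Rev(X)-O(\theta)$.
\end{proposition}

\begin{proof}
(i) If $x_{j}>\tau$, then $S(x)\geq S(x\wedge\tau)-2\Vert(x\wedge\tau)_{-j}\Vert$. When no other coordinate exceeds $\tau$ this follows from Lemma \ref{l:line}, and otherwise the right side is at most $0$. The expected loss is thus at most $2N\cdot\tau^{-1}\cdot N(1+\ln\tau)$.

(ii) Let $\mu$ be an auction. Call a value \emph{high} if it exceeds $\tau/2$. We define an auction $\mu^{\prime}$. If another buyer has a high value, buyer $i$ gets and pays nothing. Otherwise he faces his menu in $\mu$, enlarged for each $j\in K_{i}$ by the allocation $e^{j}$ at the price
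\[
\pi_{j}:=\tau/2-b_{i}\bigl((\tau/2)e^{j}\bigr)\geq0.
\]
Here $b_{i}$ is viewed as a function of his own values, the other bids being fixed. Ties are broken in favor of his outcome in $\mu$.

The function $b_{i}$ is nondecreasing and $1$-Lipschitz in each coordinate. So if $x_{j}$ is not high, then $x_{j}-\pi_{j}\leq b_{i}(x_{j}e^{j})\leq b_{i}(x)$, and the new entry for $j$ is not chosen. Thus $\mu^{\prime}$ agrees with $\mu$ when no value is high, and serves at most one buyer otherwise. It is therefore an auction. We compare $R(\mu;X)$ with $R(\mu^{\prime};X\wedge\tau)$.

\emph{At least two high values.} Apply Lemma \ref{l:line} to $\mu$ and a largest coordinate $j$. Given $X_{-j}$, the posted prices yield at most $1$ in expectation, and $X_{-j}$ contains a high value with probability at most $2N/\tau$. The term $B$ contributes at most
\[
\sum_{l\neq j}\E\bigl[X_{l}\one_{X_{j}\geq\max\{X_{l},\tau/2\}}\bigr]\leq\sum_{l\neq j}\E\Bigl[\frac{X_{l}}{\max\{X_{l},\tau/2\}}\Bigr]\leq\frac{2N(1+\ln\tau)}{\tau}.
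\]
Summing over $j$, the revenue of $\mu$ from these profiles is $O(\theta)$.

\emph{One high value.} Fix $j$, and fix $x_{-j}$ with no high value. Let $a,p_{u}$ and $a^{\prime},p_{u}^{\prime}$ be given by Lemma \ref{l:line} for $\mu$ and $\mu^{\prime}$. Then $a^{\prime}\geq a$, with equality on $[0,\tau/2]$. The new entry for $j$ is a best entry for the type $(\tau/2)e^{j}$. As in \cite{HN25}, we add the two IC inequalities between this type and a nearly proportional one, namely the buyer's type at the profile $(\tau,x_{-j})$. They give $(\tau/2)(a^{\prime}(\tau)-1)+\Vert x_{-j}\Vert\geq0$, that is,
\begin{equation}\label{eq:top}
1-a^{\prime}(\tau)\leq2\Vert x_{-j}\Vert/\tau.
\end{equation}

For each level $u$ we compare $p_{u}\Prob[a(X_{j})>u]$, which is at most $1$, with $p_{u}^{\prime}\Prob[a^{\prime}(X_{j}\wedge\tau)>u]$. If $u<a(\tau/2)$ the two are equal. If $a(\tau/2)\leq u<a^{\prime}(\tau)$, then the truncation has no effect and $\tau/2\leq p_{u}^{\prime}\leq p_{u}$. When $p_{u}^{\prime}=p_{u}$ or $p_{u}=\infty$ nothing is lost. Otherwise (\ref{eq:regular}), with $p=p_{u}$ and $v$ decreasing to $p_{u}^{\prime}$, bounds the loss by $2/\tau$. The remaining levels have measure at most $2\Vert x_{-j}\Vert/\tau$, by (\ref{eq:top}).

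The terms $B$ of the two auctions differ only when $X_{j}$ is high, which adds at most $4\Vert x_{-j}\Vert/\tau$. The total loss given $x_{-j}$ is thus $O((1+\Vert x_{-j}\Vert)/\tau)$. Integrating over the $x_{-j}$ with no high value and summing over $j$ gives $O(\theta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:A}]
The seller first finds the right units. With $O(\ln(N/\delta))$ samples, all $N$ empirical distribution functions are uniformly within $1/6$ of the true ones with probability at least $1-\delta/2$, by the Dvoretzky--Kiefer--Wolfowitz inequality. Let $v_{0}$ be the largest empirical median. Then $\Prob[X_{j}>v_{0}]\leq2/3$ for all $j$, and $\Prob[X_{j}\geq v_{0}]\geq1/3$ for some $j$.

The second fact gives $\Rev(X)\geq v_{0}/3$. The first, together with (\ref{eq:regular}) for $v$ decreasing to $v_{0}$, gives $p\,\Prob[X_{j}\geq p]\leq2v_{0}$ for all $p$ and $j$. If $v_{0}=0$, then $X=0$ and any auction will do. Otherwise divide all values and payments by $2v_{0}$. In the new units Proposition \ref{p:tail} applies and $\Rev(X)\geq1/6$. So an additive loss of $\eps/6$ is acceptable.

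Put $\tau:=(C_{1}N^{2}/\eps)^{2}$, with $C_{1}$ so large that the two losses in Proposition \ref{p:tail} add up to at most $\eps/12$. Put
\[
m:=\lceil C_{2}(N+\ln(1/\eps))\rceil,\qquad M:=2m,\qquad\kappa:=\frac{\eps}{24M^{c}},
\]
where $c$ is the constant of Proposition \ref{p:learn}. For a large absolute constant $C_{2}$ we have $m\geq\log_{2}\tau+3$ and $N^{2}\tau2^{-m}\leq\kappa/4$.

Let $u_{j}$ be the largest $u\leq\tau$ with $\Prob[X_{j}\geq u]\geq2^{-m}$, and let $X_{j}^{\prime}:=X_{j}\wedge u_{j}$. The vector $X^{\prime}$ is normalized, and its marginals are $M$-tame by Lemma \ref{l:tame}(ii). Each $X_{j}^{\prime}$ differs from $X_{j}\wedge\tau$ with probability at most $2^{-m}$. Hence $\mathrm{D}_{\kappa}(X\wedge\tau,X^{\prime})\leq\kappa/4$ and $\Rev(X^{\prime})\geq\Rev(X\wedge\tau)-\kappa/4$.

The seller now draws fresh samples, truncates them at $\tau$, and runs the procedure of Section \ref{s:learn}. By Proposition \ref{p:learn}, with probability at least $1-\delta/2$ its output satisfies
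\[
R(\mu^{\ast};X\wedge\tau)\geq\Rev(X\wedge\tau)-\eps/12.
\]
Proposition \ref{p:tail} then gives $R(\mu^{\ast};X)\geq\Rev(X)-\eps/6$. Both $\kappa^{-4}$ and $\tau\kappa^{-2}$ are at most $\eps^{-4}$ times a fixed power of $M$, so the number of samples is as claimed.
\end{proof}

\noindent\textbf{Remarks.} \emph{(a)} One factor of $1/\eps$ is spent on the search for a light moat. It can be saved if the seller knows that, in the units of the above proof, the densities (apart from atoms at the top) are at most $H$. Increase $m$ to at least $\log_{2}H$, and let her choose only among the $Y$ whose densities on the cells are at most $2^{M}$. Every pair with $a\geq M$ then satisfies the first part of (\ref{eq:moat}), since its moats have length at most $2M\kappa^{6M}$. So we may take $a\leq M+NM$, which gives $\ln(\tau/r)\lesssim\ln(1/\kappa)$. The proofs now go through with $V=\kappa^{-1}\ln(1/\kappa)$. Taking $\tau$ of order $N^{2}\eps^{-1}\ln(N/\eps)$, as Proposition \ref{p:tail} allows, the number of samples becomes
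\[
\mathrm{poly}\bigl(n,k,\ln H,\ln(1/\eps)\bigr)\cdot\eps^{-3}\ln(1/\delta).
\]
We do not know whether $\eps^{-3}$ suffices for all regular distributions.

\emph{(b)} Proposition \ref{p:learn} does not require the true marginals to be tame. It is enough that they are close to tame ones, in which case the benchmark is the revenue of the latter.

\emph{(c)} The learned auction uses lotteries even when $\mu$ is deterministic. As usual, truthfulness refers to a buyer's expected payoff over these lotteries, for every fixed profile of the other bids.

\section{Other Feasibility Constraints\label{s:other}}

The supply constraints entered the proofs only through (\ref{eq:Gamma}). Theorems \ref{th:A}, \ref{th:B} and \ref{th:C} therefore hold, with the same bounds, for every $\Gamma$ that satisfies it, where $\Rev$ now refers to auctions with allocations in $\Gamma$.

In particular, take any downward-closed family of sets of buyer--good pairs. Delete the pairs that can never be allocated, and let $\Gamma$ be the convex hull of the indicator vectors of the family. This covers:

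\begin{enumerate}
\item \emph{unit-demand} buyers, for whom the feasible sets are the matchings;

\item buyers who are additive up to a \emph{capacity}, a \emph{matroid}, or any other downward-closed constraint;

\item goods with \emph{several copies}, and joint restrictions on which buyers may be served together.
\end{enumerate}

In each case the number of samples depends on the constraint only through the number of buyer--good pairs.

\end{document}
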